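\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}
\def\bE{\mathbf E}\def\bP{\mathbf P}\def\BB{\mathbb B}
\def\cC{\mathcal C}\def\cG{\mathcal G}\def\cI{\mathcal I}\def\cN{\mathcal N}
\def\sx{\mathsf x}\def\sy{\mathsf y}\def\sa{\mathsf a}\def\sc{\mathsf c}
\def\hS{\widehat S}\def\d{\,\mathrm d}

\title{Inverting local times and crossings in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we study a random walk on $\Z^3$ conditioned on its local times and on the number of its crossings of each directed edge. We first define a Brownian burglar in space. It is Brownian motion conditioned on all the events that are invariant under exchanging pieces of the path between double points. Then we prove that this burglar is the fine mesh limit of the conditioned walk, for every symmetric finite-range step distribution with isotropic covariance. We further show that its law has no atoms, and that it is approximated by cutting the Brownian path at finitely many double points and following a uniform Eulerian tour. This carries the mesh limit theorems of Lupu, Sabot and Tarr\`es and of Li and Zheng, with the crossings observed, to a setting where the limit has no local times. The proof combines the Pfaffian structure of Eulerian tours with Lawler's bound $\xi_3(1,1)>1/2$ on the intersection exponent.
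\end{abstract}

\tableofcontents

\section{Introduction}

Suppose the police know how long a burglar stayed at each address of a city, and how often he drove down each street in each direction, but none of the dates. What can they say about his route? The burglar is due to Warren and Yor \cite{WY}, who described one-dimensional Brownian motion given its local times. Aldous \cite{Ald} treated the same conditioning through the genealogy of the excursion.

The problem reappeared as the inversion of Ray-Knight identities. Sabot and Tarr\`es \cite{ST} and Lupu, Sabot and Tarr\`es \cite{LST19} solved it on graphs in the presence of a loop soup of intensity $1/2$, and the mesh limit on the line was obtained in \cite{LST21}. Li and Zheng \cite{LZ} treated every intensity on trees, including intensity $0$, which is a Markov chain given its own local times. Their basic object is the \emph{vertex-edge repelling jump process}: the chain conditioned on both its local times and its crossings. After averaging over the crossings, they identify the mesh limits with the diffusions of \cite{WY,AHS}. Dremaux \cite{Dre} has recently characterized these diffusions by axioms.

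All these mesh limits are one-dimensional, and their construction rests on continuous local times and a change of scale. On a general graph the chain given its local times and crossings is still explicit. Its jump chain is a uniform Eulerian trail, counted by the BEST theorem (see \cite{HKST}). In dimension $d\ge4$ nothing is left to chance in the limit, since a Brownian path is simple and its occupation measure determines it. In dimension three there are double points but no local times.

(Q1) Does a random walk on $\Z^3$, conditioned on its local times and crossings, have a mesh limit?

The crossing numbers are the sufficient statistic in the theory of partial exchangeability of Diaconis and Freedman \cite{DF}; see \cite{HH} for transient chains. They are unchanged when two pieces of the path with the same endpoints are exchanged, and such exchanges connect all paths with the same crossings. Most exchanges on the lattice are microscopic and have no Brownian counterpart. The crossing field could therefore retain less information than the Brownian exchanges do, and the amount could depend on the lattice.

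(Q2) Which information about the Brownian path survives in the crossing field as the mesh goes to zero?

Werner \cite{Wer} introduced the related rewiring of loop soups at double points. Lehmkuehler, Qian and Werner \cite{LQW} showed that, in the plane, the classes of this rewiring differ from what the discrete picture suggests. So the passage to the limit is not a formality.

(Q3) Can the limiting burglar be constructed from the Brownian path by rewiring?

In this paper we answer (Q1)-(Q3). The mesh limit exists and does not depend on the step distribution. The surviving information is exactly the $\sigma$-field $\cI$ of events invariant under exchanges at typical double points (Theorem \ref{main}). The limit is approximated by uniform Eulerian tours through finitely many double points (Theorem \ref{construction}). To our knowledge this is the first non-degenerate mesh limit of such an inversion in a setting where points are polar. We do not treat dimension two or conditioning on local times alone; see Remark \ref{open}.

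The main idea is to forget the order of the path gradually. We cut the walk at a Poisson set of self-intersections of intensity $\lambda$. For a walk with $T$ steps, $\lambda\asymp T^{-1/2}$ is a continuum operation, while $\lambda\asymp\log T$ forgets everything but the crossings. The rate at which macroscopic information is lost is a sum of squared influences, and we show that this sum is polynomially small in $\lambda\sqrt T$. Two ingredients are needed. The first is an expansion of the influences in an orthonormal family (Proposition \ref{algebra}). The second says that the crossings almost never reveal \emph{where} the macroscopic double points are (Proposition \ref{double}).

The Pfaffian description of Eulerian tours comes from \cite{CL,Bou}. The orthonormal family built on it, and the replacement of a vertex by random switches, were used by Anari \cite{Ana} to sample tours. Sums of squared influences come from noise sensitivity \cite{BKS}, and the reduction to finitely many macroscopic switches is in the spirit of \cite{GPS}.

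Here is the plan. The results are stated in \S\ref{s:results}. In \S\ref{s:tours} we represent the inversion by Eulerian tours. In \S\ref{s:sparse} we compare sparse cutting with the full inversion, using an estimate on double visits that is proved in \S\ref{s:double}. The mesh limit is taken in \S\ref{s:limit}. Appendix \ref{app} collects facts on random walks and intersection local times.

\section{Statements of main results}\label{s:results}

\subsection*{Notations}
Let $p$ be a symmetric probability measure on $\Z^3$ whose support is finite and generates $\Z^3$, with covariance matrix $a^2I$. Let $b$ be the length of its longest step. We denote by
\begin{itemize}
\item $S=(S_0,\dots,S_T)$ the random walk with steps $p$ started at $0$, and $N:=\sqrt T$;
\item $\hS\in C([0,1],\R^3)$ the linear interpolation of $t\mapsto S_{tT}/(aN)$;
\item $p_t$ and $G$ the transition function and the Green function of the walk;
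\item $\BB(z,r)$ the open Euclidean ball, and $h(z,r)$ the probability that $S$ visits it;
\item $B$ a standard Brownian motion in $\R^3$ on the time interval $[0,1]$;
\item $\alpha(\mathrm ds\,\mathrm dt)=\delta_0(B_s-B_t)\d s\d t$ its self-intersection local time \cite{Ros}, a Radon measure on $\{0\le s<t\le1\}$.
\end{itemize}
Path space carries the uniform topology. Constants $c,C\in(0,\infty)$ may change from line to line.

\subsection{The Brownian burglar in space}
A \emph{chord} of $B$ is a pair $v=(s,t)$ with $s<t$ and $B_s=B_t$. Its \emph{duration} is $t-s$. Two chords $v=(s,t)$ and $w=(s',t')$ are \emph{interlaced} if their endpoints alternate, say $s<s'<t<t'$. The \emph{swap} $B^{vw}$ is then the continuous path that follows $B$ successively on
\[[0,s],\quad[t,t'],\quad[s',t],\quad[s,s'],\quad[t',1].\]

\begin{definition}
Let $\cI$ be the $\sigma$-field of Borel sets $A$ of paths such that, almost surely, $1_A(B^{vw})=1_A(B)$ for $\alpha\otimes\alpha$-almost every interlaced pair $(v,w)$. The \emph{Brownian burglar} is the conditional law of $B$ given $\cI$. We write $B'$ for a conditionally independent copy of $B$ given $\cI$.
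\end{definition}

The occupation measure of $B$ is $\cI$-measurable. The law of $(B,B')$ is invariant under rotations.

\subsection{Mesh limit of the conditioned walk}
The crossing field of $S$ is $\cN(xy):=\#\{1\le i\le T:S_{i-1}=x,\ S_i=y\}$. Given $\cN$, the walk is uniform among the paths from $0$ with these crossings. Let $S'$ be a conditionally independent copy of $S$ given $\cN$.

\begin{theorem}\label{main}
As $T\to\infty$, $(\hS,\hS')$ converges in law to $(B,B')$. Moreover, for every bounded continuous function $F$ on path space,
\[\Big(\hS,\ \E[F(\hS)\mid\cN]\Big)\overset{d}{\longrightarrow}\Big(B,\ \E[F(B)\mid\cI]\Big).\]
\end{theorem}

The continuous-time version is the analogue on $\Z^3$ of the vertex-edge repelling jump process of \cite[\S3.1]{LZ} at intensity $0$.

\begin{corollary}\label{ctmc}
Assume $p(0)=0$ and let $X$ be the Markov chain started at $0$ with jump rates $p(y-x)$, run up to time $T$. Let $X'$ be a conditionally independent copy of $X$ given its local times and crossings. Then $(X_{tT},X'_{tT})_{0\le t\le1}/(aN)$ converges in law to $(B,B')$.
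\end{corollary}

\subsection{Construction from finitely many double points}
Fix $K\ge1$. Given $B$, take a Poisson set of chords with intensity $K\alpha$, and join two chords when they are interlaced. The \emph{span} of a connected component is the distance between its first and last endpoints. Call a component \emph{large} if its span exceeds $1/K$. We will see that only finitely many chords lie in large components.

Cut $B$ at the endpoints of these chords. The pieces are the edges of a finite directed graph whose vertices are the chords. Let $B^K$ be the path obtained by following a uniform Eulerian trail of this graph, from the initial piece to the final one.

\begin{theorem}\label{construction}
Each $B^K$ is a Brownian motion, and for every bounded continuous $F$,
\[\E[F(B^K)\mid B]\longrightarrow\E[F(B)\mid\cI]\quad\text{in }L^2\text{ as }K\to\infty.\]
Moreover $\P(B'=B)=0$. In other words, the Brownian burglar almost surely has no atoms.
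\end{theorem}

\begin{remark}\label{open}
On a tree the net flow through each edge is fixed by the endpoints of the path. On $\Z^3$ it is additional information, which $\cN$ records. It is natural to ask whether $\cI$ is generated by the occupation measure and the Stratonovich line integrals of $B$, and whether the walk conditioned on local times alone has a mesh limit. We leave both questions open. Our proof does not apply in the plane, because \eqref{triple} below uses that near-triple points are scarce.
\end{remark}

\section{The inversion as a uniform Eulerian tour}\label{s:tours}

\subsection{Cutting the walk along chords}\label{ss:chords}
Give the steps of $S$ independent uniform labels, and let $\cG_\infty$ be generated by the unordered set of labelled steps. Then $\E[F(\hS)\mid\cG_\infty]=\E[F(\hS)\mid\cN]$.

View $S$ as a function on $[0,T+1)$ that is constant on each $[i,i+1)$. Given $S$ and $\lambda>0$, let $\cC$ be a Poisson process with intensity $\lambda/2$ on
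\[\{(i,j,u):i\neq j,\ S_i=S_j,\ u\in[0,1)\}.\]
A point $v=(i,j,u)$ is a \emph{chord} with label $u$, site $z_v:=S_i$, and numbered endpoints $i+u$ and $j+u$. Thus each unordered pair of visits to a site carries a Poisson$(\lambda)$ number of chords.

Cut the path at all endpoints, and join the final and initial pieces into a single \emph{root edge}. This gives a directed graph $\Gamma$ on $\cC$ with all in-degrees and out-degrees equal to two. A vertex remembers only its site and its label. An edge remembers its list of labelled steps and the number of the endpoint it leaves from, and the root edge remembers where it was joined. Put $\cG_\lambda:=\sigma(\Gamma)\supset\cG_\infty$.

At each vertex there are two ways to match the incoming edges with the outgoing ones. Passing from one to the other is called \emph{flipping} the vertex. A choice at every vertex is a \emph{tour} if it forms a single circuit. We fix a reference tour depending only on $\Gamma$, and set the \emph{switch} $\sigma_v$ to $+1$ or $-1$ according as the matching at $v$ agrees with it or not.

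\begin{lemma}\label{uniform}
Conditionally on $\cG_\lambda$, the tour followed by $S$ is uniform.
\end{lemma}
\begin{proof}
The tours of $\Gamma$ are in bijection with the configurations (labelled walk and chords) whose graph is $\Gamma$. If $d_x$ is the number of visits to $x$, the density of a configuration is
\[\prod_ip(S_i-S_{i-1})\cdot(\lambda/2)^{|\cC|}\exp\Big(-\lambda\sum_x\binom{d_x}2\Big),\]
which depends only on $\Gamma$.
\end{proof}

Read a tour starting from the root edge. Put $A_{vw}=1$ if it visits $v,w$ in the order $vwvw$, $A_{vw}=-1$ for the order $wvwv$, and $A_{vw}=0$ otherwise. So $A$ is skew-symmetric, and $A_{vw}\ne0$ means that $v$ and $w$ are interlaced. By the theorems of Cohn and Lempel \cite{CL} and Bouchet \cite{Bou} (see \cite[\S3]{Ana}), the principal minors satisfy
\begin{equation}\label{minor}
\det A_D=1_{\{\text{flipping the vertices of }D\text{ gives a tour}\}},\qquad D\subset\cC.
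\end{equation}
In particular, flipping $v$ and $w$ gives a tour exactly when they are interlaced, and this operation is the swap.

\subsection{The influence of a switch}
In this part $\Gamma$ is fixed. We write $\bP,\bE$ for the uniform measure on tours, and $V_v$ for the variance of $\sigma_v$.

\begin{proposition}\label{algebra}
There are numbers $Q_{vw}$ and functions $\kappa_{vw}=-\kappa_{wv}$ of the tour, for $v\neq w$, with the following properties.
\begin{enumerate}
\item[(i)] $\sigma_v-\bE\sigma_v=\sum_{w\ne v}Q_{vw}\kappa_{vw}$ and $\sum_{w\ne v}Q_{vw}^2=V_v$.
\item[(ii)] $\kappa_{vw}$ vanishes unless $v$ and $w$ are interlaced, and it changes sign under their swap.
\item[(iii)] For every $U\subset\cC$ and every function $f$ of the tour,
\[\sum_{v,w\in U,\ v\ne w}\bE[f\kappa_{vw}\mid\sigma_{U^c}]^2\le2\,\bE[f^2\mid\sigma_{U^c}].\]
\item[(iv)] For every $v$, every $W\subset\cC\setminus\{v\}$ and $s=\pm1$,
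\[\sum_{w\in W}Q_{vw}^2\le4\,\bP(\sigma_v=s,\ v\text{ is interlaced with some }w\in W).\]
\end{enumerate}
\end{proposition}

\begin{proof}
Order $\cC$, and let $A$ be the matrix of the reference tour. We work in the exterior algebra of $\R^{\cC}$, with its orthonormal basis $(e_D)_{D\subset\cC}$. Let $\psi$ be the unit vector proportional to
\[\exp\Big(\sum_{v<w}A_{vw}\,e_v\wedge e_w\Big)=\sum_D\operatorname{Pf}(A_D)\,e_D.\]
By \eqref{minor}, $D\mapsto\psi(D)^2$ is the law $\bP$. Let $\sa_v^*=e_v\wedge{}$, let $\sa_v$ be its adjoint, and put
\[\sx_v=\sa_v^*+\sa_v,\qquad\sy_v=\sa_v^*-\sa_v.\]
Each of these flips $v$ up to a sign. They anticommute pairwise, $\sx_v$ is symmetric with square $1$, and $\sy_v$ is skew-symmetric with square $-1$. The product $\sx_v\sy_v$ is multiplication by $\sigma_v$. Since $\sa_v\psi=\sum_wA_{vw}\sa_w^*\psi$, we have
\begin{equation}\label{cayley}
\sy_v\psi=\sum_wQ_{vw}\sx_w\psi,\qquad Q:=(I-A)(I+A)^{-1},
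\end{equation}
and $Q$ is orthogonal. On tours, define $\kappa_{vw}:=(\sx_v\sx_w\psi)/\psi$. The operator $\sx_v\sx_w$ is a skew-symmetric signed double flip, which gives (ii). Hence $\bE\kappa_{vw}=0$. Applying $\sx_v$ to \eqref{cayley} gives $\sigma_v=Q_{vv}+\sum_{w\neq v}Q_{vw}\kappa_{vw}$, and (i) follows.

Call a vector $\varphi\neq0$ \emph{Gaussian} if the operators $\ell=\sum_v(s_v\sx_v+t_v\sy_v)$ with $\ell\varphi=0$ form a space of dimension at least $|\cC|$. As $\ell^2=|s|^2-|t|^2$, this space is then the graph of an orthogonal map. So there is an orthogonal matrix $O$ such that the operators $\sc_v=\frac12(\sx_v-\sum_wO_{vw}\sy_w)$ annihilate $\varphi$. They satisfy
\[\sc_v\sc_w+\sc_w\sc_v=0,\qquad\sc_v\sc_w^*+\sc_w^*\sc_v=\delta_{vw},\qquad\sx_v=\sc_v+\sc_v^*.\]
Therefore the vectors $\sx_v\varphi=\sc_v^*\varphi$ are orthogonal with norm $|\varphi|$. The same is true of the vectors $\sx_v\sx_w\varphi=\sc_v^*\sc_w^*\varphi$ with $v<w$.

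The vector $\psi$ is Gaussian by \eqref{cayley}. If $\varphi$ is Gaussian, $\ell^2=0$ and $\ell\varphi\ne0$, then $\ell\varphi$ is Gaussian. Indeed it is annihilated by $\ell$ and by those annihilators of $\varphi$ that anticommute with $\ell$, and the latter have codimension at most one. The projections onto $\{\sigma_u=\pm1\}$ are $\sa_u\sa_u^*$ and $\sa_u^*\sa_u$. So if $\Pi$ is the projection onto a possible value of $\sigma_{U^c}$, then $\varphi=\Pi\psi$ is Gaussian. For $v,w\in U$, $\Pi$ commutes with $\sx_v\sx_w$, so the conditional expectation in (iii) equals $\langle f\varphi,\sx_v\sx_w\varphi\rangle/|\varphi|^2$. Now (iii) is Bessel's inequality.

Finally let $H$ be the event in (iv) and $w\in W$. By \eqref{cayley}, $Q_{vw}=\langle\psi,\sx_w\sy_v\psi\rangle$. The operator $\sx_w\sy_v$ is a symmetric signed double flip, so the tours with $\sigma_v=s$ contribute half of this sum. Only tours in which $v,w$ are interlaced contribute. Thus
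\[Q_{vw}=2\langle\sx_w\sy_v\psi,1_H\psi\rangle=2\langle\sx_w\psi,\sy_v1_H\psi\rangle,\]
and Bessel's inequality gives (iv).
\end{proof}

\section{Sparse cutting approximates the inversion}\label{s:sparse}

Fix $k\ge2$, and call \emph{marked} the $k$ steps with the smallest labels. In this section $f$ takes values in $[-1,1]$, and is a function of $\cG_\infty$ and of the order in which $S$ makes the marked steps. Constants may depend on $k$ but not on $f$.

\begin{proposition}\label{sparse}
For all large $K$ and $\lambda=K/N$,
\[\limsup_{T\to\infty}\E\big[(\E[f\mid\cG_\lambda]-\E[f\mid\cG_\infty])^2\big]\le CK^{-c}.\]
\end{proposition}

We need one geometric input, whose proof is postponed to \S\ref{s:double}. For $z\in\Z^3$ and $r\le r'$, define the event of a \emph{double visit}
\[E(z,r,r'):=\big\{S_0,S_T\notin\BB(z,r'),\text{ and }S\text{ exits }\BB(z,r')\text{ between two visits to }\BB(z,r)\big\}.\]

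\begin{proposition}\label{double}
There are constants $K_*,r_*\ge1$, $c_0\in(0,1]$ and $C$ such that the following holds whenever $\max(r_*,K_*/\lambda)\le r\le r'$. After giving the chords additional independent labels, one can find an event $E^*=E^*(z,r,r')$ contained in $E=E(z,r,r')$ such that
\begin{gather}
\P(E^*)\le C\,h(z,r')\,(r/r')^{3+c_0},\label{rare}\\
\P\big(E\setminus E^*\,\big|\,\cG_\lambda,\ (\sigma_v:z_v\in\BB(z,r))\big)\le C(r/r')^{c_0}.\label{hidden}
\end{gather}
\end{proposition}

The exponent in \eqref{rare} exceeds the dimension, so the exceptional events can be summed over all centres.

Write $\bP,\bE$ for conditioning on $\cG_\lambda$, and put
\[\Delta_v:=\bE\big[(\bE[f\mid\sigma_v]-\bE f)^2\big]=\frac{\bE[f(\sigma_v-\bE\sigma_v)]^2}{V_v},\]
with $\Delta_v=0$ if $V_v=0$. Since $\bE|\sigma_v-\bE\sigma_v|=V_v$, we have $\Delta_v\le V_v$.

\begin{lemma}\label{influence}
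Let $\lambda\le20\log T$, $r=\max(r_*,K_*/\lambda)$ and $n=N/r$. If $n$ is large enough, then $\E\sum_v\Delta_v\le Cn^{-c}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{sparse}]
Let $\Phi(\lambda)=\E[\E[f\mid\cG_\lambda]^2]$. The quantity to be bounded is $\Phi(\lambda)-\Phi(\infty)$. By Lemma \ref{uniform}, $\E[f\mid\cG_\lambda]^2$ is a function of the configuration that does not involve $\lambda$. Deleting a chord $v$ replaces it by $\bE[f\mid\sigma_v]^2$. Differentiating the Poisson law therefore gives
\[\Phi'(\lambda)=\frac1\lambda\,\E\sum_v\big((\bE f)^2-\bE[f\mid\sigma_v]^2\big)=-\frac1\lambda\,\E\sum_v\Delta_v.\]
With $\lambda_1=20\log T$, Lemma \ref{influence} yields $\Phi(K/N)-\Phi(\lambda_1)\le CK^{-c}+o(1)$.

It remains to show that $\Phi(\lambda_1)-\Phi(\infty)\to0$. An ordering of the labelled steps into a path amounts to a bijection $\pi_x$ from arrivals to departures at every site $x$, subject to forming one circuit. Here the start counts as an arrival and the end as a departure. Given $\cG_\infty$, all orderings are equally likely. Given $\cG_\lambda$, their probabilities are proportional to $\prod_xw_x(\pi_x)$. The weight $w_x$ is the law of the product of the transpositions carried by the chords at $x$, taken in the order of their labels, each being kept with probability $1/2$.

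Let $d=d_x\ge2$. Each transposition $\tau$ occurs at rate $\lambda$, and acts on $w_x$ by the orthogonal projection $(1+\tau)/2$. The operator $\sum_\tau(1-\tau)$ has spectral gap $d$ \cite{DS}. Hence $\E[\|w_x-1/d!\|_2^2\mid S]\le e^{-\lambda d/2}$. At $\lambda=\lambda_1$, since $d\le T+1$,
\[\P\big(\max_\pi|d!\,w_x(\pi)-1|>T^{-2}\,\big|\,S\big)\le T^4(d!)^2T^{-10d}\le CT^{-12}.\]
There are at most $T+1$ visited sites. So with probability tending to one, the two conditional laws have density ratio $1+O(1/T)$.
\end{proof}

\subsection{Proof of Lemma \ref{influence}}
Note that $1\le\lambda r\le C\log n$. Put $\beta=c_0/100$ and
\[r'=Nn^{-2\beta},\qquad\rho=Nn^{-\beta},\qquad\rho'=Nn^{-\beta^2},\]
so that $r\ll r'\ll\rho\ll\rho'\ll N$. Say that $w\neq v$ is \emph{near} $v$ if $|z_v-z_w|\le\rho$, and \emph{far} from $v$ otherwise. Set
\[M_{vw}=\bE[f\kappa_{vw}],\qquad t_v=\sum_{w\text{ far}}Q_{vw}^2\le V_v.\]
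Proposition \ref{algebra}(i) and the Cauchy--Schwarz inequality give, when $V_v>0$,
\begin{equation}\label{split}
\Delta_v\le2\sum_{w\text{ near}}M_{vw}^2+2\,\frac{t_v}{V_v}\sum_{w\text{ far}}M_{vw}^2.
\end{equation}
By (iii) with $U=\cC$, we have $\sum_{v,w}M_{vw}^2\le2$.

\medskip\noindent\textbf{(1) Near pairs.} For $z\in\Z^3$, cut $S$ at all its visits to $\BB(z,2\rho)$. Let $H_z$ be the event that at least two of the resulting pieces, other than the initial and the final one, contain marked steps. Let $U$ be the set of chords with site in $\BB(z,2\rho)$. Changing the switches in $U$ only permutes the intermediate pieces. So $H_z$ is determined by $\cG_\lambda$ and $\sigma_{U^c}$, and outside $H_z$ these data also determine $f$.

By (ii) and (iii), the matrix $(\bE[f\kappa_{vw}\mid\sigma_{U^c}])_{v,w\in U}$ thus has Hilbert--Schmidt norm at most $\sqrt2\cdot1_{H_z}$. Minkowski's inequality gives $\sum_{v,w\in U}M_{vw}^2\le2\bP(H_z)^2$. Every near pair lies in $U$ for at least $c\rho^3$ centres $z$. Hence
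\begin{equation}\label{nearsum}
\sum_v\sum_{w\text{ near}}M_{vw}^2\le C\rho^{-3}\sum_z\bP(H_z)^2.
\end{equation}

On $H_z$ the walk visits the ball, makes a marked step, returns, makes another marked step, and returns again. The marked times are uniform and independent of $S$, and by \eqref{green},
\[\sup_x\sum_{u=1}^T\E_x\Big[\frac{\rho}{\rho+|S_u-z|}\Big]\le C\rho N.\]
The strong Markov property gives $\P(H_z)\le Ch(z,2\rho)(\rho/N)^2$. By \eqref{sausage},
\begin{equation}\label{triple}
\rho^{-3}\sum_z\P(H_z)\le C.
\end{equation}

Let $H_z'=H_z\setminus E(z,2\rho,\rho')$. On $H_z'$, either $\BB(z,\rho')$ contains $S_0$ or $S_T$, or the two marked steps end in $\BB(z,\rho')$. In the second case one factor $\rho N$ above is replaced by
\[\sup_x\sum_{y\in\BB(z,\rho')}\frac{G(y-x)\,\rho}{\rho+|y-z|}\le C\rho\rho'.\]
For the case of $S_0$ we use $\sum_{|z|<\rho'}h(z,2\rho)\le C\rho\rho'^2$. The case of $S_T$ is the same by time reversal and translation invariance. Thus $\rho^{-3}\sum_z\P(H_z')\le C\rho'/N$.

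By \eqref{hidden}, $\bP(H_z)\le\bP(H_z')+\bP(E^*(z,2\rho,\rho'))+C(\rho/\rho')^{c_0}$. Use this for one of the two factors in \eqref{nearsum}, and apply \eqref{rare}, \eqref{triple} and \eqref{sausage}. The expectation of \eqref{nearsum} is then at most
\[C\rho'/N+C(N/\rho')^2(\rho/\rho')^{c_0}\le Cn^{-c}.\]

\medskip\noindent\textbf{(2) Far pairs close to the ends of the path.} Suppose $|z_v|\le2r'$ and $v$ is interlaced with a far chord. Then $S$ comes back within distance $2r'$ of $0$ after leaving $\BB(0,\rho/2)$. Call this event $H$; it has probability at most $Cr'/\rho$. By (ii), $M_{vw}=\bE[f1_H\kappa_{vw}]$ for all such $v$ and all far $w$. By (iii), the sum of these $M_{vw}^2$ is at most $2\bP(H)$, whose expectation is at most $Cn^{-\beta}$. The chords within distance $2r'$ of $S_T$ are treated in the same way.

\medskip\noindent\textbf{(3) The remaining far pairs.} Let $z_v$ be at distance more than $2r'$ from $S_0$ and $S_T$. Let $z$ be a nearest point to $z_v$ in the grid $(\lfloor r\rfloor\Z)^3$, and write $E_v^*=E^*(z,r,r')$. The event $I_v$ that $v$ is interlaced with a far chord is contained in $E(z,r,r')$. Apply (iv) with $s$ the less likely value of $\sigma_v$, so that $\bP(\sigma_v=s)\le V_v/2$. By \eqref{hidden},
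\begin{equation}\label{tail}
t_v\le C(r/r')^{c_0}V_v+4\bP(I_v\cap E_v^*).
\end{equation}

Let $Y_z$ be the number of chords with site in $\BB(z,r)$ whose endpoints are separated by an exit from $\BB(z,4r)$. Use H\"older's inequality with \eqref{rare}, and \eqref{moments} with a large exponent. Since \eqref{sausage} bounds the sum of $h(z,r')$ over the grid by $CTr'/r^3$, we get
\[\E\sum_v\bP(I_v\cap E_v^*)\le\sum_{z\text{ in the grid}}\E\big[Y_z1_{E^*(z,r,r')}\big]\le C\lambda r\,\frac{Tr'}{r^3}\Big(\frac r{r'}\Big)^{3+c_0/2}\le Cn^{-c_0/3}.\]
Call $v$ exceptional if $\bP(I_v\cap E_v^*)>n^{-c_0/6}V_v$. For these chords we use $\Delta_v\le V_v$ instead of \eqref{split}. Their expected total contribution is at most $Cn^{-c_0/6}$. For the other chords \eqref{tail} gives $t_v\le Cn^{-c_0/6}V_v$, so their far terms in \eqref{split} add up to at most $Cn^{-c_0/6}$. Together with (1) and (2), this proves the lemma.\qed

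\section{Double visits under the conditional law}\label{s:double}

The goal of this section is Proposition \ref{double}. We show that, around a double visit, a positive fraction of the scales offer a local rearrangement that destroys it. These rearrangements can be combined freely, so tours with the double visit form an exponentially small fraction of all tours.

The constants will be chosen in the order $\theta$, $R$, $(\eta,K_*,r_*)$, $\varepsilon$, $L$. Let $r_j=rR^j$, and let $m$ be the largest integer with $2r_m\le r'$. If $m\le0$ we take $E^*=\emptyset$, so assume $m\ge1$. Define the shells, rings and zones
\begin{gather*}
\Sigma_j=\{r_j\le|x-z|<r_j+b\},\qquad\mathcal A_j=\{r_j+b\le|x-z|<r_{j+1}\},\\
Z_j=\{(1+\eta)r_j\le|x-z|\le(1-\eta)r_{j+1}\}\subset\mathcal A_j,
\end{gather*}
with $0\le j\le m$ for shells and $0\le j<m$ otherwise. The walk cannot jump over a shell. An \emph{excursion} in $\mathcal A_j$ is a maximal stay in $\mathcal A_j$, together with its entrance and exit steps. It is a \emph{traversal}, inward or outward, if it joins the two shells, and a \emph{cap} otherwise. On $E$, each ring has $2\nu_j\ge4$ traversals, half of them in each direction. The excursions in $\mathcal A_j$ depend only on $\Gamma$ and on the switches in $\mathcal A_j$.

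Using the additional labels, declare each chord with site in $Z_j$ \emph{active} with probability $K_*/(\lambda r_j)$. Given $S$, the active chords in $Z_j$ are Poisson with intensity $K_*/r_j$ per pair of visits to a site.

\begin{definition}
Three distinct traversals $(\gamma_0,\gamma_1,\gamma_2)$ of $\mathcal A_j$ form a \emph{braid} if $\gamma_0$ and $\gamma_1$ have opposite directions and $\gamma_0$ carries, in this order, endpoints of active chords $w_-,w,w_+$ whose other endpoints lie on $\gamma_2,\gamma_1,\gamma_2$ respectively. The ring is \emph{reducible} if it has four traversals and contains a braid, or six traversals which split into two braids.

An active chord in $Z_j$ is \emph{long} if its endpoints lie on different excursions in $\mathcal A_j$. It is \emph{attached} if it is not long and an endpoint of a long chord of $Z_j$ lies between its own endpoints. The ring is \emph{crowded} if it has more than $L$ long or attached chords. It is \emph{good} if it is reducible and not crowded.
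\end{definition}

Let $E^*$ be the event that $E$ holds and fewer than $\varepsilon m$ rings are good.

\subsection{Proof of \eqref{hidden}}
Condition on $\cG_\lambda$, on the set of active chords, and on all inactive switches. These include the switches in $\BB(z,r)$. The tour is then uniform on a finite set $\mathcal T$.

Consider a tour with a braid $(\gamma_0,\gamma_1,\gamma_2)$. Flipping $w$ turns $\gamma_0$ and $\gamma_1$ into two caps, and splits the tour into two circuits with one cap on each. One of the caps passes through $w_-$ and the other through $w_+$. Flip whichever of $w_\pm$ lies on the cap that is not on the circuit of $\gamma_2$. This merges the two circuits, and turns that cap and $\gamma_2$ into one cap and one traversal. So we obtain a tour in which the three traversals of the braid have become one. The other excursions are unchanged, and the two flipped chords are long both before and after.

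Treating its one or two braids in this way, we can reduce a good ring to exactly two traversals. A chord that was neither long nor attached has no flipped endpoint between its own endpoints, so it is still not long. Hence the reduced ring has at most $L$ long chords, and the flipped chords are among them.

For a tour $\omega\in\mathcal T$ in $E\setminus E^*$ and a set $J$ of its good rings, let $\omega_J\in\mathcal T$ be obtained by reducing the rings of $J$ one after another, by some fixed rule. From $\omega_J$ we recover $J$ as the set of rings with two traversals. There are then at most $2^{L|J|}$ possibilities for the flipped chords, hence for $\omega$. Consequently
\[|\mathcal T|\ge\sum_{\omega\in E\setminus E^*}\ \sum_J2^{-L|J|}\ge|\mathcal T\cap(E\setminus E^*)|\,(1+2^{-L})^{\varepsilon m}.\]
Since $R^{-m}\le2Rr/r'$, this is \eqref{hidden} for a small enough $c_0$.\qed

\subsection{Proof of \eqref{rare}}
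We use two lemmas, proved below. A traversal with prescribed endpoints is the walk conditioned to go through $\mathcal A_j$ from one given shell point to another.

\begin{lemma}\label{braid}
Let $\theta>0$. For all large $R$ there are $\eta,K_*,r_*$ such that the following holds for $r_j\ge r_*$. Take independent traversals of $\mathcal A_j$ with arbitrary prescribed endpoints, half of them in each direction, together with their active chords. Four of them contain a braid with probability at least $1-\theta/R$. Six of them split into two braids with probability at least $1-\theta$.
\end{lemma}

\begin{lemma}\label{crowded}
Given the other constants, $L$ can be chosen so that
\[\P(E,\text{ at least }\varepsilon m\text{ rings are crowded})\le h(z,r')R^{-4m}.\]
\end{lemma}

Extend $S$ and its chords to infinite time, and restart the walk at its first visit to $\BB(z,r')$. This accounts for the factor $h(z,r')$. Record the successive visits to a shell different from the previous one. On $E$, the shell indices up to time $T$ form a nearest-neighbour sequence from $m$ to $m$, with $\nu_j\ge2$ steps from $j+1$ to $j$.

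We take a union bound over these sequences. There are at most $4^{\sum\nu_j}$ of them with given $(\nu_j)$. Each is an initial segment of the recorded sequence with probability at most $(C/R)^{\sum\nu_j}$, where $C$ does not depend on $R$. Given the sequence and the endpoints of all traversals, the traversals are independent and have the laws in Lemma \ref{braid}. The bound therefore factorizes over the rings. An unconstrained ring contributes at most
\[\sum_{\nu\ge2}(4C/R)^\nu\le C_1R^{-2}.\]
A ring that is not reducible contributes at most
\[(4C/R)^2\,\theta/R+(4C/R)^3\,\theta+\sum_{\nu\ge4}(4C/R)^\nu\le C_1(\theta+1/R)R^{-3}.\]
Here $C_1\ge1$ depends only on $p$. Choose $\theta$ and $R$ with $C_1(\theta+1/R)\le1/8$, and then $\varepsilon$ with $(8C_1R)^{2\varepsilon}\le2$. Summing over the set of reducible rings,
\[\P(E,\text{ at most }2\varepsilon m\text{ rings are reducible})\le h(z,r')\,2^m\Big(\frac{R^{-3}}8\Big)^m(8C_1R)^{2\varepsilon m}\le h(z,r')\Big(\frac{R^{-3}}2\Big)^m.\]
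With Lemma \ref{crowded}, this gives \eqref{rare} for $c_0\le\log2/\log R$.\qed

\subsubsection{Proof of Lemma \ref{braid}}
\textbf{(a) Reduction to free walks.} Since $p$ is symmetric, a reversed inward traversal is an outward one. So we read all traversals outwards, and remember their directions only as names. Keep the portion between the first passages at radii $4r_j$ and $r_{j+1}/2$.

Let $x$ be the start of this portion, $y$ its end, and $H(\cdot)$ the probability of leaving $\mathcal A_j$ at the prescribed exit point. Given $x$, its density with respect to a free walk is $1_{\{\text{avoids }\Sigma_j\}}H(y)/H(x)$. A free walk from $x$ avoids $\Sigma_j$ with probability at least $1/2$. By the Harnack inequality at radius $r_{j+1}/2$, the density is at most a constant independent of $R$. It thus suffices to bound, for free walks, the probability that they avoid $\Sigma_j$ and the required braids are missing.

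\textbf{(b) A Brownian estimate.} Take independent Brownian motions started on the sphere of radius $4$. For an integer $q>24$, cut each into $q$ pieces at its first passages at the radii $4(R/8)^{i/q}$, $1\le i\le q$. Let $\mathsf G_i$ be the graph on the motions in which two are joined if their $i$-th pieces intersect. By \eqref{lawler}, given the earlier pieces, a specified edge is absent from $\mathsf G_i$ with probability at most $CR^{-\xi/q}$, where $\xi>1/2$. Disjoint edges are conditionally independent.

Suppose there are four motions. If $\mathsf G_i$ contains no path of length two, then it misses two disjoint edges. This has conditional probability at most $CR^{-2\xi/q}$. There are $12$ paths of length two. If none occurs for three values of $i$, then at least $q-24$ of the graphs contain none. This has probability at most $C_qR^{-2\xi(q-24)/q}$, which is $o(1/R)$ for $q$ large.

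If a path does occur three times, call its middle vertex $\gamma_0$. At least one of its two ends has the direction opposite to $\gamma_0$. Call that end $\gamma_1$ and the other $\gamma_2$. The three occurrences provide intersections in the order required for a braid.

With six motions, all the $\mathsf G_i$ are complete with probability $1-o(1)$ as $R\to\infty$. Both triples (in, out, in) and (out, in, out) then have the required intersections.

\textbf{(c) Back to the lattice.} Fix $R$. Take any sequence with $\eta\to0$, $K_*\to\infty$ and $r_j\to\infty$, along which the rescaled starting points converge. By \eqref{ilt}, we may assume that the rescaled walks and their pairwise intersection measures converge almost surely. If the walks avoid $\Sigma_j$ along a subsequence, the limits almost surely stay at positive distance from the unit ball, so the walks eventually lie in $Z_j$. If two limiting pieces intersect, their intersection local time is positive by Lemma \ref{support}. The mean number of active chords between the corresponding lattice pieces then tends to infinity. So the upper limit of the probability in (a) is bounded by the estimates in (b). As the sequence was arbitrary, the lemma follows.\qed

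\subsubsection{Proof of Lemma \ref{crowded}}
Restart the infinite walk at its first visit to $\BB(z,r')$, as before. Here constants may depend on $R,\eta,K_*$. Let $D_j$ be the number of long or attached chords in $Z_j$. We claim that for every non-empty set $J$ of rings,
\begin{equation}\label{kac}
\E\prod_{j\in J}D_j\le mC^{|J|}.
\end{equation}
Markov's inequality and a union bound then bound the required probability by $h(z,r')\,m2^m(C/L)^{\varepsilon m}$, which suffices for $L$ large.

To prove \eqref{kac}, expand the product by the Mecke formula. For each $j\in J$ we choose a site $x_j\in Z_j$ visited on two different excursions in $\mathcal A_j$, with weight $K_*/r_j$. For an attached chord we also choose a site $y_j$, with weight $K_*/r_j$, and replace one of these two visits by visits to $y_j,x_j,y_j$ within one excursion. So each $j$ contributes two groups of visits, and the $2|J|$ groups occur in some order.

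Between consecutive groups, of rings $j$ and $j'$ say, the walk leaves $\mathcal A_j$. At that moment it is at distance at least $c\max(r_j,r_{j'})$ from $Z_{j'}$. Summing over the time of the next visit thus gives a Green function bounded by
\[C(r_jr_{j'})^{-1/2}R^{-|j-j'|/2}.\]
The initial Green function is at most $C/r_m\le C(r_{\rm first}r_{\rm last})^{-1/2}$, where the indices are the rings of the first and last groups. Altogether the powers of the radii multiply to $\prod_{j\in J}r_j^{-2}$.

The sum over $x_j$ gives $(K_*/r_j)|Z_j|\le Cr_j^2$. The sum over $y_j$ gives $(K_*/r_j)\sum_{y\in Z_j}G(y-x_j)^2\le C$. Finally, the sum of $\prod R^{-|j-j'|/2}$ over all sequences of $2|J|$ ring indices is at most $mC^{|J|}$. This proves \eqref{kac}.\qed

\section{Mesh limit of the inversion}\label{s:limit}

In this section $\lambda=a^3K/N$. By \eqref{ilt}, the chords of $S$, with times divided by $T$, converge jointly with $\hS$ to the Poisson chords of $B$ with intensity $K\alpha$, away from the diagonal. We first show that short chords can be ignored, and then identify the limit.

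\subsection{Components of the interlacement graph}
We record three deterministic facts about a finite graph $\Gamma$.

First, swaps connect all tours. Indeed, if two tours differ on $D\ne\emptyset$, then $A_D\neq0$ by \eqref{minor}, and swapping an interlaced pair of $D$ brings the tours closer.

Second, the components and their spans do not depend on the tour. To see this, note that the endpoints of one component cut the circuit into arcs, and each other component lies in a single arc. A swap inside the component only permutes its arcs other than the one containing the root. So it changes no span, and no interlacement involving another component. Since the swap is reversible, the component itself stays connected.

Third, under the uniform measure the switches in different components are independent, because $A$ is block diagonal.

\begin{lemma}\label{short}
For fixed $K$ and $\tau>0$,
\[\lim_{\delta\to0}\limsup_{T\to\infty}\P\big(\text{a component of span}\ge\tau T\text{ contains a chord of duration}\le\delta T\big)=0.\]
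\end{lemma}
\begin{proof}
Put $D=\sqrt\delta\,T$ and assume $2D<\tau T$. Let $v$ be such a chord, and let $w$ be interlaced with it. We use the truncated Green function $G_D=\sum_{t\le D}p_t$ and \eqref{green}.

Suppose $w$ has duration more than $D$. Among the three gaps between the four endpoints, two have length at most $\delta T$ and the third is longer than $D/2$. The expected number of such pairs is at most
\[C\lambda^2T\sum_xG_{2\delta T}(x)^2\sum_{t\ge D/3}p_t(x)\le C\lambda^2T\sqrt{\delta T/D}\le C_K\delta^{1/4}.\]

Otherwise $\{v,w\}$ has span at most $2D$, so a third chord is interlaced with $v$ or $w$. On the circuit, the two endpoints of any of these three chords are not adjacent. Hence each pair of chords is joined by exactly two of the six arcs. One arc contains the root. Of the other five, at least four lie within the span of $\{v,w\}$. So one pair of chords is joined by a single non-root arc, and each of the other two pairs by two, at least one of which has length at most $2D$. The expected number of such triples is at most
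\[C\lambda^3T\sum_{x,y}G(x)G_{3D}(x)\,G(y)G_{3D}(y)\,G(x-y)\le C\lambda^3T\sqrt D\le C_K\delta^{1/4}.\qedhere\]
\end{proof}

The event in Lemma \ref{short} is witnessed by finitely many chords. So the same statement holds for the Poisson chords of $B$, and only finitely many of them lie in large components. Almost surely their endpoints are distinct and no span equals $1/K$, because the mean measures of $\alpha$ and $\alpha\otimes\alpha$ are absolutely continuous.

On the lattice, call a component large if its span exceeds $T/K$. Let $\cG^K$ be generated by $\cG_\lambda$ and the switches outside the large components. Let $S^K$ be obtained by resampling the tour given $\cG^K$.

Fix a sequence $T\to\infty$. By Skorokhod's representation, we may assume that $\hS$ and its intersection measure converge almost surely to $B$ and $a^{-3}\alpha$. By Lemma \ref{short}, the Poisson chords can then be coupled so that those in large components converge in probability. In particular, the finite graphs that they define agree with probability tending to one. Writing $P_KF(B):=\E[F(B^K)\mid B]$, we get for bounded continuous $F$
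\begin{equation}\label{fixedK}
\E[F(\hS^K)\mid S]\longrightarrow P_KF(B)\quad\text{in }L^2.
\end{equation}
By Lemma \ref{uniform} and the same convergence, $B^K$ with its chords in large components has the same law as $B$ with its chords in large components. In particular $P_K$ is a contraction of $L^2$ of Wiener measure.

\subsection{Proofs of Theorems \ref{main} and \ref{construction}}
By approximation in $L^2$, it suffices to consider a bounded Lipschitz $F$. Put
\[Y_T=\E[F(\hS)\mid\cN],\qquad Y_T^K=\E[F(\hS)\mid\cG^K].\]

\textbf{(1) Existence of the limit.} Join the marked steps, in the order of their occurrence, by a polygonal path with equally spaced times. Let $f$ be the value of $F$ on the rescaled polygon. Then $\limsup_T\|f-F(\hS)\|_2\to0$ as $k\to\infty$, and Proposition \ref{sparse} applies to a constant multiple of $f$. Also, resampling the components that are not large only rearranges the path within time intervals of length at most $T/K$. It moves $\hS$ by at most its modulus of continuity at $1/K$, up to $O(1/N)$. Taking first $k$ and then $K$ large, we obtain
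\[\epsilon_K:=\limsup_{T\to\infty}\|Y_T^K-Y_T\|_2\longrightarrow0\quad\text{as }K\to\infty.\]
Now $Y_T$ is a function of $S$, and $\E[Y_T^K\mid S]=\E[F(\hS^K)\mid S]$. So \eqref{fixedK} gives
\[\limsup_T\|Y_T-P_KF(B)\|_2\le\epsilon_K.\]
Hence $P_KF$ converges in $L^2$ to some Borel function $H$, and $Y_T\to H(B)$ in $L^2$.

\textbf{(2) The limit is invariant.} Resampling does not change $Y_T$, so $\E[Y_TF'(\hS^K)]=\E[Y_TF'(\hS)]$ for every bounded continuous $F'$. In the limit, $\langle H,P_KF'\rangle=\langle H,F'\rangle$, and this extends to all $F'\in L^2$. Taking $F'=H$ shows that $H(B^K)=H(B)$ almost surely.

Every tour has positive conditional probability. So $H$ is unchanged by the swap of any interlaced pair of Poisson chords with span more than $1/K$. By the Mecke formula, and since $K$ is arbitrary, $H$ is $\cI$-measurable.

\textbf{(3) Every invariant survives.} Let $g$ be bounded and $\cI$-measurable. By the Mecke formula, $g(B)$ is almost surely unchanged by each swap of chords in large components. The same is true for $B^K$, which has the same law jointly with its chords. Hence it is true for every tour of the finite graph. As swaps connect the tours, $g(B^K)=g(B)$ almost surely. Thus
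\[\langle g,P_KF\rangle=\E[g(B^K)F(B^K)]=\langle g,F\rangle.\]
Letting $K\to\infty$ and using (2), we get $H(B)=\E[F(B)\mid\cI]$. This proves the second statement of Theorem \ref{main} and the convergence in Theorem \ref{construction}. The convergence of the pair follows from
\[\E[F'(\hS)F(\hS')]=\E[F'(\hS)Y_T]\longrightarrow\E[F'(B)F(B')].\]

\textbf{(4) There are no atoms.} Jensen's inequality gives $\E[Y_T^2]\le\E[(Y_T^K)^2]$. In the limit, $\E[F(B)F(B')]\le\E[F(B)F(B^K)]$, and this extends to all $F\in L^2$. Sum over the indicators of a finite partition of path space, and refine the partition until it separates points. We obtain $\P(B'=B)\le\P(B^K=B)$.

A tour other than the original one gives a path different from $B$. Otherwise, at the first chord $(s,t)$ where the two tours differ, we would have $B_{s+u}=B_{t+u}$ for all small $u>0$. This is impossible, since almost surely no rational time is a double time. So $\P(B^K=B)$ is the mean of the inverse of the number of tours.

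The set of interlaced pairs has positive $\alpha\otimes\alpha$-measure with positive probability. By scaling and independence of disjoint time intervals, this holds almost surely. The number of interlaced pairs in large components, and hence the number of tours, therefore tends to infinity in probability with $K$. Thus $\P(B'=B)=0$.\qed

\begin{proof}[Proof of Corollary \ref{ctmc}]
Given the jump chain, the law of the local times depends only on the numbers of visits, hence only on the crossings. So, given the number of jumps, the jump chains of $X$ and $X'$ have the joint law of $(S,S')$. Both $X$ and $X'$ have the law of the unconditioned chain. By the law of large numbers, after rescaling each is uniformly close to its rescaled jump chain, with probability tending to one. The claim follows from Theorem \ref{main}.
\end{proof}

\appendix
\section{Random walk estimates and intersection local times}\label{app}

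The Harnack inequality, the local limit theorem and the following bounds are standard \cite{LL}:
\begin{equation}\label{green}
p_t(x)\le\frac{Ce^{-c|x|^2/(t+1)}}{(t+1)^{3/2}},\qquad G(x)\le\frac C{1+|x|},\qquad G_D(x)\le\frac{Ce^{-c|x|/\sqrt D}}{1+|x|}.
\end{equation}
A walk from $x$ ever visits $\BB(z,r)$ with probability at most $Cr/(r+|x-z|)$, and this probability is at most $1/2$ if $|x-z|\ge3r$ and $r$ is large. Covering the path by balls at its successive displacements by $r$ gives
\begin{equation}\label{sausage}
\sum_{z\in\Z^3}h(z,r)\le CTr,\qquad1\le r\le2N.
\end{equation}

Let $Y_z$ be as in step (3) of the proof of Lemma \ref{influence}. If $4r\le r'$, $\lambda r\ge1$ and $0\notin\BB(z,r')$, then for every integer $q\ge1$,
\begin{equation}\label{moments}
\E[Y_z^q]\le C_q\,h(z,r')(\lambda r)^q.
\end{equation}
Indeed, consider the successive stays from an entrance into $\BB(z,2r)$ to the next exit from $\BB(z,4r)$. Their number has a geometric tail. For two different stays, Kac's moment formula and the bound $\sum_{y\in\BB(z,r)}G(y-x)^2\le Cr$ show that the number of coincidences in $\BB(z,r)$ has $q$-th moment at most $C_qr^q$. Given the walk, $Y_z$ is Poisson with mean $\lambda$ times the total number of these coincidences.

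We use the invariance principle for intersection local times (see \cite{LG} and \cite[Chapter 5]{Chen}) in the following form. Jointly with $\hS\to B$, and vaguely on $\{0\le s<t\le1\}$,
\begin{equation}\label{ilt}
N^{-1}\sum_{i<j}1_{\{S_i=S_j\}}\,\delta_{(i/T,\,j/T)}\overset{d}{\longrightarrow}a^{-3}\alpha.
\end{equation}
The same holds for the pairwise intersections of independent walks whose rescaled starting points converge. The joint form follows from the usual proof. On a rectangle of times, replace the coincidence indicator by a smooth kernel of width $\epsilon$ in the rescaled space, which gives a continuous functional of the paths. By the local limit theorem and \eqref{green}, the second moment of the error converges to its Brownian counterpart, which tends to $0$ with $\epsilon$.

Lawler \cite{Law96,Law98} proved that there are $\xi>1/2$ and $C$ with the following property. If $W,W'$ are independent Brownian motions in $\R^3$, started at arbitrary points of the unit sphere and stopped at radius $\rho$, then
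\begin{equation}\label{lawler}
\P(\text{the ranges of }W\text{ and }W'\text{ are disjoint})\le C\rho^{-\xi}.
\end{equation}

The last fact is classical, and we include a proof for completeness.

\begin{lemma}\label{support}
Let $W,W'$ be independent Brownian motions in $\R^3$, with intersection local time $\widetilde\alpha$. Almost surely, for all open intervals $I,J\subset(0,\infty)$, if $W(I)\cap W'(J)\ne\emptyset$ then $\widetilde\alpha(I\times J)>0$.
\end{lemma}
\begin{proof}
By countability we may fix $I$, $J$ and a compact interval $I_0\subset I$, and consider only intersections with $W(I_0)$. Call a measure $\mu$ \emph{regular at scale $\rho$} if
\[\mu(\R^3)\ge\rho^2/\Lambda\qquad\text{and}\qquad\iint|y-y'|^{-1}\mu(\mathrm dy)\mu(\mathrm dy')\le\Lambda\rho^3.\]
Choose $\Lambda$ so that the occupation measure of a Brownian motion, run until it has moved by $\rho/2$, fails to be regular with probability at most $2^{-8}$.

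Let $x_0\in2^{-n}\Z^3$, and consider $W$ after its first visit to $\BB(x_0,2^{-n})$ following time $\min I_0$. For $\rho=2^{-i}$ with $n/2\le i\le n$, take the piece that starts at the next passage at distance $2\rho$ from $x_0$ and runs until it has moved by $\rho/2$. These pieces are independent after recentring, so all fail to be regular with probability at most $2^{-4n}$. A bounded region contains $O(2^{3n})$ centres. By the Borel--Cantelli lemma, almost surely every $x\in W(I_0)$ has, for arbitrarily small $\rho$, a regular piece of $W|_I$ at distance between $\rho/2$ and $4\rho$ from $x$.

Fix such a path $W$. By the second moment method, a Brownian motion from $x$ accumulates positive intersection local time with this piece before leaving $\BB(x,8\rho)$, with probability at least $c(\Lambda)$. By Blumenthal's law, it accumulates intersection local time with $W|_I$ immediately. Now apply the strong Markov property of $W'$ at its first visit to $W(I_0)$ after each rational time in $J$.
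\end{proof}

\end{document}
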